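\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{note}{\medskipamount}{\medskipamount}{\footnotesize}{}{\footnotesize\itshape}{.}{.5em}{}
\theoremstyle{note}
\newtheorem{digression}[theorem]{Digression}

\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\I{\mathsf i}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cL{\mathcal L}
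\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cZ{\mathcal Z}
\def\bT{\overline{\mathcal T}}
\def\cf{\mathfrak f}\def\cg{\mathfrak g}
\def\se{\mathsf e}\def\sfb{\mathsf b}\def\sr{\mathsf r}\def\st{\mathsf t}\def\sD{\mathsf D}
\def\one{\mathbf 1}

\begin{document}

\title[Hirota equations for Hurwitz spaces]{Hirota equations and Dubrovin--Zhang hierarchies for Hurwitz spaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carlet, van de Leur, Posthuma, and Shadrin found Hirota quadratic equations for the descendent potential of the Dubrovin--Frobenius manifold of the Catalan numbers, and later for the spaces of rational functions with two poles, one of them simple. We construct such equations, in all descendent times, for every Hurwitz Dubrovin--Frobenius manifold. The genus of the curve, the orders of the poles, and the primary differential are arbitrary. We then prove that these equations are equivalent to the Dubrovin--Zhang hierarchy: up to a fixed Gaussian factor and an elementary symmetry, their formal solutions at a semisimple point are exactly its tau-functions. Finally we derive a Lax representation for all flows.
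\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Consider the Hurwitz space of pairs $(\Sigma,x)$, where $\Sigma$ is a compact Riemann surface of genus $g$ and $x$ is a meromorphic function with $m$ poles of orders $n_1,\dots,n_m$. Dubrovin showed in~\cite[Lecture 5]{Dub} that each of its primary differentials makes it a semisimple Dubrovin--Frobenius manifold of rank
\[
N=2g-2+m+d,\qquad d=n_1+\dots+n_m .
\]
The subject of this paper is the integrable hierarchy that governs the total descendent potential $\cD$ of this manifold.

The functions $x=p+t^1+t^2/p$ on the Riemann sphere form the manifold of the higher genera Catalan numbers. Carlet, van de Leur, Posthuma, and Shadrin proved in~\cite{CLPS1} that its potential satisfies Hirota quadratic equations, and that these lead to the extended nonlinear Schr\"odinger hierarchy. In~\cite{CLPS2} they treated $g=0$ and $(n_1,n_2)=(N-1,1)$. Both papers point out that this construction of a hierarchy is not known to be equivalent to that of Dubrovin and Zhang~\cite{DZ}.

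We prove the following for all $g$, all $n_1,\dots,n_m$, and all primary differentials.
\begin{enumerate}
\item After multiplication by a fixed Gaussian factor, $\cD$ satisfies the explicit Hirota equations~\eqref{HQE}. They contain all $N$ series of descendent times (Theorem~\ref{thm:desc}).
\item With the same factor, every tau-function of the Dubrovin--Zhang hierarchy satisfies these equations. Conversely, every formal solution based at a point of the manifold is such a tau-function, up to a factor that visibly drops out of the equations (Theorem~\ref{thm:equiv}).
\item The equations imply the Sato equations of the $(n_1,\dots,n_m)$-reduced $m$-component KP hierarchy, extended by $2g+m-1$ further series of flows (Theorem~\ref{thm:lax}).
\end{enumerate}
For $g>0$ the Hirota equations contain a convergent sum over a lattice of rank $g$. They are nevertheless equations for the usual genus expansion. A non-perturbative completion is needed only in (3).

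\begin{digression}[on Hirota equations for descendent potentials]
The method of vertex operators is due to Givental~\cite{G3}, whose paper covers $g=0$, $m=1$. The case $g=0$, $m=2$ with the differential $dp/p$ is treated by Milanov and Tseng~\cite{MT}, see also~\cite{M1,CvdL}. Cheng and Milanov~\cite{CM} treat the orbifold lines $\mathbb P^1_{n-2,2,2}$. Recently Milanov~\cite{M3} obtained Hirota equations for the three elliptic orbifold lines with three orbifold points. They contain an infinite sum of vertex operators of theta-function type, as ours do, and they keep the descendents of the unit as parameters. We know of no earlier Hirota equations in all times for a Hurwitz space with $m\geq3$ or $g\geq 1$. For the dispersionless theory see~\cite{Kri,Dub,Bas,Ma}.
\end{digression}

\begin{digression}[on topological recursion]
The closest results for general curves come from topological recursion. Guo, Ji, and Zhang~\cite{GJZ} conjectured that a restriction of the descendent potential is a tau-function of a reduced $m$-component KP hierarchy, after a Gaussian correction and, for $g>0$, the non-perturbative completion of~\cite{EM,BE}. They proved this for $m=1$. Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin~\cite{ABDKS1,ABDKS2} proved KP integrability of the (non-perturbative) differentials on an arbitrary curve. We therefore regard the part of (3) that involves only the KP times as essentially known. These times account for $d-1$ of the $N$ series. What is new here is the remaining $2g+m-1$ series and the equivalence (2).
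\end{digression}

\begin{digression}[on the constrained KP hierarchy]
Liu, Zhang, and Zhou~\cite{LZZ} conjectured that for $g=0$, $(n_1,n_2)=(n,1)$ the Dubrovin--Zhang hierarchy is the constrained KP hierarchy with suitably defined additional flows. Corollary~\ref{cor:cKP} gives this identification for any number of simple poles, with the additional flows of Theorem~\ref{thm:lax}. For two poles the question can also be approached through Legendre-type transformations~\cite{LWZ,Y}, and we claim no priority in that case.
\end{digression}

The proof of (1) follows the plan of~\cite{G3,MT,CLPS1}. We build a single-valued one-form and reduce its behaviour at each critical point to the KdV hierarchy. The removal of logarithms by a shift of times depending on the spectral parameter also comes from~\cite{M1,MT,CLPS1}. We describe the times as singularity and monodromy data of functions on $\Sigma$, as in Krichever's work on the Whitham hierarchy~\cite{Kri}, and so avoid computing any calibration. The proof of (2) rests on a rigidity property of the linearized Hirota equations, Proposition~\ref{prop:rigid}.

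\subsection*{Organization of the paper}
Sections~\ref{sec:DF} and~\ref{sec:periods} express the structures of the Dubrovin--Frobenius manifold through functions on the curve. Section~\ref{sec:Giv} states the results on potentials and hierarchies that we quote. Section~\ref{sec:vertex} contains the local analysis at a critical point. The Hirota equations for the ancestor and descendent potentials are proved in Sections~\ref{sec:anc} and~\ref{sec:desc}, their equivalence with the Dubrovin--Zhang hierarchy in Section~\ref{sec:equiv}, and the Lax formulation in Section~\ref{sec:lax}.

\subsection*{Notation}
\begin{itemize}
\item $\I=\sqrt{-1}$ and $(-1)!!=1$.
\item $e_i$ are the standard basis vectors, $E_i=e_ie_i^T$, and $(\,,\,)$ is the standard bilinear form on $\C^N$.
\item $D=d/dx$ acts on functions on $\Sigma$.
\item $\partial_v$ is the derivative along a constant vector $v$.
\end{itemize}

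\section{The Dubrovin--Frobenius manifold}\label{sec:DF}

\subsection{The Hurwitz space}
Let $\infty_1,\dots,\infty_m$ be the poles of $x$, let $\Sigma^\circ$ be their complement, and let $\cO$ be the ring of meromorphic functions on $\Sigma$ without poles in $\Sigma^\circ$. We assume that $dx$ has $N\geq1$ simple zeros $P_i$ with distinct critical values $u^i$. These values are coordinates on a small ball $M$ in the Hurwitz space, with centre $u_0$. We fix local parameters by
\[
x=u^i+\tfrac12\zeta_i^2\quad\text{near }P_i,\qquad x=\mu^{n_a}\quad\text{near }\infty_a .
\]
The derivatives $\partial_i=\partial/\partial u^i$ are taken at fixed $x$, and $e=\sum_i\partial_i$.

Cut $\Sigma$ along a canonical system of cycles $A_j,B_j$ and along arcs leading to the poles, so that a simply connected domain $\Sigma'\subset\Sigma^\circ$ remains. Multivalued functions are always expanded in $\Sigma'$, where we fix a branch of $\log\mu$ at each pole. Let $\Ab$ be the normalized Abel map with base point $\infty_1$, and $\Pi$ the period matrix. All choices are made continuously over $M$. We often use the following fact.
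\begin{itemize}
\item[(U)] An Abelian integral without singularities that has zero $A$-periods and vanishes at $\infty_1$ is zero.
\end{itemize}

\subsection{The prime form}
The prime form $E(p,p')$ is antisymmetric, vanishes only on the diagonal, and satisfies
\begin{equation}\label{primemon}
\begin{aligned}
E(p+A_j,p')&=\pm E(p,p'),\\
E(p+B_j,p')&=\pm E(p,p')\,e^{-\pi\I\Pi_{jj}-2\pi\I(\Ab_j(p)-\Ab_j(p'))} .
\end{aligned}
\end{equation}
The differential $d_p\log\big(E(p,p')/E(p,\infty_1)\big)$ has zero $A$-periods and $B$-periods $2\pi\I\Ab_j(p')$, see~\cite{Fay}. Near the poles we trivialize $E$ by fixed square roots of $d(\mu^{-1})$. For $p$ near $\infty_a$ and $p'$ near $\infty_b$ write
\begin{equation}\label{primeexp}
E(p,p')=e^{\cE_{ab}(\mu,\mu')}\cdot
\begin{cases}1,&a<b,\\ \mu^{-1}-\mu'^{-1},&a=b,\\ -1,&a>b.\end{cases}
\end{equation}
We choose the holomorphic functions $\cE_{ab}$ so that $\cE_{ab}(\mu,\mu')=\cE_{ba}(\mu',\mu)$ and $\cE_{aa}(\infty,\infty)=0$. Fix branches of the following logarithms in $\Sigma'$, the zero branch for $b=1$. Near $\infty_a$,
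\begin{equation}\label{eps}
\log\frac{E(p,\infty_b)}{E(p,\infty_1)}=\cE_{ab}(\mu,\infty)-\cE_{a1}(\mu,\infty)+(\delta_{a1}-\delta_{ab})\log\mu+\pi\I(\varepsilon_{a1}-\varepsilon_{ab}).
\end{equation}
By~\eqref{primeexp} we can take for $\varepsilon_{ab}$ integers that are odd exactly when $b<a$. They are constant on $M$.

\subsection{The space of times}
Let $\cT$ be the vector space of collections $t$ of polynomials
\[
t_a(\mu)=\sum_{l\geq1}t_{a,l}\mu^l,\qquad s^t_a(x),\ \sigma^t_j(x)\in\C[x],\qquad \rho^t_j(x)\in x\C[x],
\]
where $1\leq a\leq m$, $1\leq j\leq g$, and $\sum_as^t_a=0$. Put
\[
\sing_a(t)=t_a(\mu)+s^t_a(x)\log\mu+\pi\I\sum_b\varepsilon_{ab}s^t_b(x).
\]

\begin{lemma}\label{lem:Phi}
For $t\in\cT$ there is a unique multivalued holomorphic function $\Phi_t$ on $\Sigma^\circ$ with the following properties. The difference $\Phi_t-\sing_a(t)$ is holomorphic at $\infty_a$, and vanishes there if $a=1$. Moreover,
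\[
\Phi_t(p+A_j)-\Phi_t(p)=2\pi\I\,\sigma^t_j(x),\qquad \Phi_t(p+B_j)-\Phi_t(p)=\rho^t_j(x)+\mathrm{const}.
\]
\end{lemma}

\begin{proof}
Every class in $H^1(\Sigma^\circ,\C)$ is represented by an algebraic one-form on the affine curve $\Sigma^\circ$. Hence a finite sum $\sum_lx^l\phi_l$, with Abelian integrals $\phi_l$, has the required monodromy and logarithmic terms. Its principal parts can be corrected by normalized integrals of the second kind, and its constant term by a constant. Uniqueness follows from (U).
\end{proof}

We use two subspaces with $\cT_0+\cT_+=\cT$:
\[
\cT_0=\{t:\ s^t,\sigma^t\text{ are constant},\ \rho^t=0\},\qquad \cT_+=\{t:\ s^t(0)=0,\ \sigma^t(0)=0\}.
\]
Let $\se_{a,l}$, $\se_a$, $\sfb_j$ be the unit vectors in the directions $t_{a,l}$, $s_a(0)$, $\sigma_j(0)$. Then $\cT_0$ has the basis $\se_{a,l}$, $\se_1-\se_a$ ($a>1$), $\sfb_j$, and $\Phi_{\sfb_j}=2\pi\I\Ab_j$.

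For $f\in\cO$ let $[f]\in\cT_0\cap\cT_+$ be the collection of its principal parts, so that $\Phi_{[f]}=f+\mathrm{const}$. We call the vectors $[f]$ with $f\in\C[x]$ \emph{trivial}, and denote by $\bT$ the quotient of $\cT$ by them.

Differentiation in $x$ induces an operator $\sD$ on $\cT$. It differentiates $s,\sigma,\rho$, drops the constant term of $\rho'$, and is fixed by requiring that $D\sing_a(t)-\sing_a(\sD t)$ be holomorphic at $\infty_a$. It does not depend on the point of $M$ and is locally nilpotent. It is surjective on the subspace $s=\sigma=\rho=0$, on the quotient by this subspace, and on the trivial vectors. The kernels have dimensions $d$, $2g+m-1$, and $1$ respectively. Hence $\sD$ is surjective on $\bT$, with an $N$-dimensional kernel.

\subsection{The metric}
Define $\psi(t)\in\C^N$ by
\[
\psi_i(t)=\frac{d\Phi_t}{d\zeta_i}(P_i).
\]
This does not depend on the branch of $\Phi_t$ and vanishes for trivial $t$. The five types of primary differentials in~\cite[Lecture 5]{Dub} are, up to normalization, the $d\Phi_t$ for the following $t\in\ker\sD$: the vectors $\se_{a,l}$ with $l<n_a$, the vectors $\se_{a,n_a}$, the vectors $\se_1-\se_a$, the vectors with the single component $\rho_j=x$, and the vectors $\sfb_j$.

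We fix a primary differential $d\Phi_\one$, where $\one$ may be any linear combination of such vectors of the same degree of homogeneity. We assume $\psi_i(\one)\neq0$ on $M$. The Dubrovin--Frobenius structure has canonical coordinates $u^i$, unit $e$, Euler field $\sum u^i\partial_i$, and metric $\eta=\sum_i\psi_i(\one)^2(du^i)^2$. Let $w^\alpha$ be flat coordinates with $\partial/\partial w^1=e$, and put $\Psi_{i\alpha}=\psi_i(\one)\,\partial u^i/\partial w^\alpha$.

\section{The period vectors and the principal hierarchy}\label{sec:periods}

\subsection{The two-point form}
Introduce the series with coefficients in $\cT_0$
\[
\chi_a(\mu)=\se_1-\se_a-[\mu^{-1}]_a,\qquad [\mu^{-1}]_a=\sum_{l\geq1}\frac{\se_{a,l}}{l\mu^l}.
\]
Their coefficients and the $\sfb_j$ span $\cT_0$. Define a bilinear form $\Omega$ on $\cT\times\cT_0$ by
\begin{equation}\label{defOmega}
\begin{aligned}
\Phi_t&=\sing_a(t)+\Omega(t,\chi_a(\mu))\quad\text{near }\infty_a,\\
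\Phi_t(p+B_j)-\Phi_t(p)&=\rho^t_j(x)+\Omega(t,\sfb_j).
\end{aligned}
\end{equation}
In particular $\Omega(\sfb_j,\sfb_{j'})=2\pi\I\Pi_{jj'}$. We also need the multivalued one-form
\[
\kappa(p)=-E(p,\infty_1)^{-2},
\]
which has no zeros or poles in $\Sigma^\circ$.

\begin{lemma}\label{lem:Omega}
The form $\Omega$ is symmetric on $\cT_0\times\cT_0$ and vanishes if one of its arguments is trivial. Moreover,
\begin{gather}
\kappa=\mu^{2\delta_{a1}-2}e^{\Omega(\chi_a(\mu),\chi_a(\mu))}d\mu\quad\text{near }\infty_a,\label{kappaexp}\\
\kappa(p+A_j)=\kappa(p),\qquad \kappa(p+B_j)=\kappa(p)\,e^{2\Phi_{\sfb_j}(p)+\Omega(\sfb_j,\sfb_j)}.\label{kappamon}
\end{gather}
\end{lemma}

\begin{proof}
By~\eqref{primeexp}, \eqref{eps}, and the uniqueness in Lemma~\ref{lem:Phi}, we have the identity of series in $1/\mu'$
\begin{equation}\label{Phichi}
\Phi_{\chi_b(\mu')}(p)=\log\frac{E(p,p')}{E(p,\infty_1)}-\cE_{1b}(\infty,\mu').
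\end{equation}
Therefore
\begin{gather*}
\Omega(\chi_b(\mu'),\chi_a(\mu))=\cE_{ab}(\mu,\mu')-\cE_{a1}(\mu,\infty)-\cE_{1b}(\infty,\mu'),\\
\Omega(\chi_b(\mu'),\sfb_j)=2\pi\I\Ab_j(p')=\Omega(\sfb_j,\chi_b(\mu')).
\end{gather*}
This gives the symmetry and~\eqref{kappaexp}. Equation~\eqref{kappamon} follows from~\eqref{primemon}.

Clearly $\Omega([x^l],\cdot)=0$. The number $\Omega(t,[x^l])$ is $-l$ times the coefficient of $x^{-l}$ in the trace of $\Phi_t-\sing(t)$ over the $d$ sheets near $x=\infty$. For large $n$ the function $D^n\Phi_t$ is meromorphic on $\Sigma$. Its trace is a polynomial in $x$, since near any finite point it is the $n$-th derivative of a trace of holomorphic functions. The trace of $\sing(t)$ is also a polynomial, because $\sum_as_a^t=0$. So the trace of $\Phi_t-\sing(t)$ contains no negative powers of $x$.
\end{proof}

\subsection{The period vector}
Define $\xi=(\xi_1,\dots,\xi_N)^T$ by
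\[
\xi_i(p)=\frac{\partial}{\partial\zeta_i(p'')}\log\frac{E(p'',p)}{E(p'',\infty_1)}\Big|_{p''=P_i}.
\]
Thus $\xi_i$ is the Abelian integral with zero $A$-periods that vanishes at $\infty_1$ and has the single singularity $-1/\zeta_i$ at $P_i$. By~\eqref{Phichi} and~\eqref{primemon},
\begin{equation}\label{xi}
\xi=\psi(\chi_a(\mu))\quad\text{near }\infty_a,\qquad \xi(p+B_j)=\xi(p)+\psi(\sfb_j).
\end{equation}
The following are versions of the Rauch variational formulas.

\begin{proposition}
Let $\beta_{ij}=(d\xi_j/d\zeta_i)(P_i)$ for $i\neq j$. For $t\in\cT$ and $v\in\cT_0$,
\begin{gather}
\partial_i\Phi_t=\psi_i(t)\xi_i,\qquad D\Phi_t=\Phi_{\sD t}-(\psi(t),\xi)+\mathrm{const},\label{var1}\\
\partial_i\Omega(t,v)=\psi_i(t)\psi_i(v),\label{var2}\\
\partial_j\psi_i(t)=\beta_{ij}\psi_j(t)\quad(i\neq j),\qquad e\,\psi(t)=\psi(\sD t),\label{var3}\\
e\,\xi=-D\xi,\qquad D\log(\kappa/dx)=-(\xi,\xi).\label{var4}
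\end{gather}
\end{proposition}

\begin{proof}
We have $\partial_i\zeta_j=-\delta_{ij}/\zeta_j$ and $D\zeta_j=1/\zeta_j$. In each equation of~\eqref{var1} the two sides thus have the same singularities, the same $A$-monodromy, and the same $B$-monodromy up to constants. So (U) applies. Equation~\eqref{var2} follows from~\eqref{var1}, \eqref{defOmega}, and~\eqref{xi}.

The equations~\eqref{var3} are the coefficients of $\zeta_i$ in $\partial_j\Phi_t=\psi_j(t)\xi_j$ and in $(e+D)\Phi_t=\Phi_{\sD t}+\mathrm{const}$. For the latter note that $(e+D)\zeta_i=0$.

Adding a constant to $x$ changes neither $\zeta_i$ nor the value of $d(\mu^{-1})$ at $\infty_1$. Hence $e+D$ annihilates $\xi$ and $\kappa/dx$. Finally, $\partial_i\log(\kappa/dx)=\xi_i^2$ by~\eqref{kappaexp}, \eqref{var2}, and~\eqref{xi}.
\end{proof}

\subsection{The calibration}
By~\eqref{var3} for $t=\one$, the $\beta_{ij}$ are the rotation coefficients of $\eta$. Let $S(z)=1+\sum_{l\geq1}S_lz^{-l}$ be any calibration. In the normalized canonical frame its flatness equations say that the columns of $\Psi S_l$ solve $\partial_j\psi_i=\beta_{ij}\psi_j$, and that $e(\Psi S_l)=\Psi S_{l-1}$, see~\cite[Lecture 3]{Dub}.

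\begin{proposition}\label{prop:times}
There is a unique basis $\st_{\alpha,l}$, $1\leq\alpha\leq N$, $l\geq0$, of $\bT$ such that $\psi(\st_{\alpha,l})=\Psi S_le_\alpha$ on $M$. It satisfies $\sD\st_{\alpha,l}=\st_{\alpha,l-1}$ and $\st_{1,0}=\one$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the space of solutions of $\partial_j\psi_i=\beta_{ij}\psi_j$ on $M$ that are annihilated by a power of $e$. A solution annihilated by $e$ is determined by its value at one point. So the kernel of $e$ is spanned by the columns of $\Psi$, and the $\Psi S_le_\alpha$ form a basis of $\mathcal S$.

By~\eqref{var3} the map $\psi\colon\bT\to\mathcal S$ intertwines $\sD$ and $e$. If its kernel were nonzero, it would contain a nontrivial $t$ with $\sD t$ trivial. Then $\Phi_t\in\C[x]$ by~\eqref{var1}, which is a contradiction. So $\psi$ is injective. It is surjective because $\ker\sD^l$ and $\ker e^l$ both have dimension $lN$.
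\end{proof}

From now on we identify the descendent times $t^\alpha_l$ with the coordinates of $t=\sum t^\alpha_l\st_{\alpha,l}\in\bT$. The two-point functions of the principal hierarchy form a symmetric bilinear form $W$ on $\bT$:
\[
\sum_{l,n\geq 0}W(\st_{\alpha,l},\st_{\beta,n})z^{-l}z'^{-n}=\frac{(\Psi S(z)e_\alpha,\Psi S(z')e_\beta)-\eta_{\alpha\beta}}{z^{-1}+z'^{-1}} .
\]
The flatness equations give $\partial_iW=\psi_i\otimes\psi_i$. By~\eqref{var2} the form $\Omega-W$ is constant on $M$. By Lemma~\ref{lem:Omega} it extends to a constant symmetric form $K$ on $\bT$. We fix $K$ and extend $\Omega$ to all pairs of vectors by
\begin{equation}\label{K}
\Omega=W+K .
\end{equation}
Equation~\eqref{var2} remains true for this extension.

The ancestor variables are $Q(t)=\Psi\big[S(z)\sum t^\alpha_le_\alpha z^l\big]_+=\sum_{l\geq 0}\psi(\sD^lt)z^l$. Put $\Xi(p)=\sum_{l\geq0}z^l(-D)^l\xi(p)$. By~\eqref{xi}, \eqref{var3}, and~\eqref{var4},
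\begin{equation}\label{Xi}
\Xi=Q(\chi_a(\mu))\quad\text{near }\infty_a,\qquad \Xi(p+B_j)=\Xi(p)+Q(\sfb_j).
\end{equation}

\subsection{The $R$ matrix}
Define $\sr(z)=\sum_{l\geq0}\sr_lz^l$, with $\sr_0=1$, by the odd parts of the expansions at $P_i$:
\begin{equation}\label{defr}
\xi_j^{\mathrm{odd}}=-\sum_{l\geq0}(\sr_l)_{ij}\frac{\zeta_i^{2l-1}}{(2l-1)!!}.
\end{equation}
The next lemma is known~\cite{DNOPS,M2}. We include a proof to fix the signs.

\begin{lemma}
We have $\sr=R^{-1}$, where $R$ is Givental's matrix. In particular, $\sr(-z)^T\sr(z)=1$.
\end{lemma}

\begin{proof}
Let $\sD t$ be trivial. By the second equation in~\eqref{var1}, the odd part of $\Phi_t$ at $P_i$ is $\sum_l(\sr_l\psi(t))_i\,\zeta_i^{2l+1}/(2l+1)!!$. The first equation then gives $z\partial_j(\sr\Psi)=[E_j,\sr]\Psi$. This says that $\Psi^{-1}\sr^{-1}e^{\diag(u)/z}$ is annihilated by $z\partial_j-\Psi^{-1}E_j\Psi$. Rescaling $x$ shows that $\sr_l$ is homogeneous of degree $-l$ in $u$. These two properties characterize $R$, and $R$ is symplectic~\cite{G1}.
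\end{proof}

\section{The Givental potentials and the Dubrovin--Zhang hierarchy}\label{sec:Giv}

\subsection{The potentials}
We work at $u_0$. Let $T=\sum_{l\geq0}T_lz^l$ and $Q=\sum_{l\geq0}Q_lz^l$, with $T_l,Q_l\in\C^N$. Let $\tau_{KdV}$ be the Witten--Kontsevich tau-function with genus parameter $\epsilon$, and put
\[
\cZ(T)=\prod_{i=1}^N\frac{\tau_{KdV}(T_*^i+\epsilon T^i)}{\tau_{KdV}(T^i_*)},\qquad T_*=z\sum_ie_i-z\,\sr(z)\psi(\one).
\]
The shift of $T_1$ is defined by the dilaton equation, which is possible since $\psi_i(\one)\neq0$. As $T_*$ has no constant term, the dimension constraint gives $\cZ\in1+\epsilon\,\C[T][[\epsilon]]$.

We say that a form $f(\zeta)d\zeta$, with $f$ a Laurent series, has \emph{regular trace} if $f$ contains no negative odd powers of $\zeta$. Put $[\zeta]=\sum_{l\geq0}(2l-1)!!\,\zeta^{-2l-1}z^l$. The bilinear form of Kontsevich's theorem~\cite{Kon} says that, for each $i$, the form
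\begin{equation}\label{KdV}
\exp\Big(\sum_{l\geq0}(T^i_l-\bar T^i_l)\frac{\zeta^{2l+1}}{(2l+1)!!}\Big)\cZ(T-[\zeta]e_i)\,\cZ(\bar T+[\zeta]e_i)\,d\zeta
\end{equation}
has regular trace. It belongs to $\C[T,\bar T]((\zeta))[[\epsilon]]\,d\zeta$.

In these rescaled variables the quantization of $R$ is the following map $\C[T]\to\C[Q]$:
\[
\hat Rf=\Big(e^{\frac12\sum(\partial_{T_l},V_{ln}\partial_{T_n})}f\Big)\Big|_{T=\sr Q},\qquad \sum_{l,n\geq0}V_{ln}z^lz'^n=\frac{1-\sr(z)\sr(z')^T}{z+z'} .
\]
The ancestor potential is $\cA=\hat R\cZ$. We count the descendent times from the point $u_0$ of the small phase space. Givental's formulas~\cite{G2} for $\cD$ and for the action of $\hat S^{-1}$ then read
\begin{equation}\label{Giv}
\cD(\epsilon t)=\exp\big(\tfrac12W(t,t)+\text{an affine function of }t\big)\,\cA(Q(t)),
\end{equation}
and $\epsilon^2\log\cD\in\C[[t,\epsilon]]$. A formal power series in $t$ is a sequence of symmetric multilinear forms on $\bT$, so this ring does not depend on a choice of basis.

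\subsection{The hierarchy}
Let $X=t^1_0$, so that $\partial_X=\partial_\one$, and normalize the flat coordinates by $w_\alpha=W(\one,\st_{\alpha,0})$. Let $\cR$ be the ring of series $\sum_{j\geq0}\epsilon^jf_j$ of the following kind. Each $f_j$ is a polynomial in the $\partial_X^lw$, $l\geq1$, homogeneous of degree $j$ for $\deg\partial_X^lw=l$, with coefficients in $\C[[w-w(u_0)]]$.

We use the following theorem of Dubrovin and Zhang~\cite{DZ} and Buryak, Posthuma, and Shadrin~\cite{BPS}. There is a symmetric bilinear form $W^\epsilon=W+O(\epsilon^2)$ on $\bT$ with values in $\cR$ such that $F=\epsilon^2\log\cD$ satisfies
\begin{equation}\label{DZ}
\partial_v\partial_{v'}F=W^\epsilon(v,v')\quad\text{at}\quad w_\alpha=\partial_X\partial_{\st_{\alpha,0}}F,\qquad v,v'\in\bT .
\end{equation}
The flows $\partial_vw_\alpha=\partial_XW^\epsilon(\st_{\alpha,0},v)$ commute, and $\partial_vW^\epsilon(v',v'')$ is symmetric in $v,v',v''$. These flows form the Dubrovin--Zhang hierarchy.

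By a \emph{tau-function} of this hierarchy we mean $\exp(F/\epsilon^2)$, where $F\in\C[[t,\epsilon]]$ solves~\eqref{DZ} and $w=w(u_0)$ at $t=\epsilon=0$. By the commutativity and the symmetry, every initial condition $w(X,\epsilon)\in\C[[X,\epsilon]]^N$ with this constant term comes from such an $F$. It is unique up to an affine function of $t$.

\section{The vertex operators}\label{sec:vertex}

Fix $i$, put $\zeta=\zeta_i$, and expand all functions at $P_i$. For $f\in\zeta^{-1}\C[[\zeta]]$ put $D^{-1}f=\int_0^\zeta f\zeta\,d\zeta$. To a vector $I\in\zeta^{-1}\C^N[[\zeta]]$ we attach
\[
\cf=\sum_{l\in\Z}I_lz^l,\quad I_l=(-D)^lI,\qquad \langle Q,\cf\rangle=\res_{z=0}(Q(-z),\cf(z))\,dz=-\sum_{l\geq0}(Q_l,D^{-l-1}I).
\]
Since $I_{-l-1}=O(\zeta^{2l+1})$, all sums in this section converge $\zeta$-adically. Let $\cf_+$ and $\cf_-$ be the parts of $\cf$ with $l\geq0$ and $l<0$. The vertex operator
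\[
(\Gamma^{\cf}f)(Q)=e^{\langle Q,\cf\rangle}f(Q+\cf_+)
\]
maps $\C[Q]$ to $\C[Q]((\zeta))$.

From now on $\cf$ is attached to $I=\xi$, so $\cf_+=\Xi$. Iterating the second equation in~\eqref{var1} we find
\begin{equation}\label{Phif}
\Phi_t\equiv\langle Q(t),\cf\rangle\pmod{\C[x]}.
\end{equation}

\subsection{Conjugation by $R$}
The series $\cg=\sr\cf=\sum J_lz^l$ is attached to the vector $J=\sum_l\sr_l(-D)^{-l}\xi$. By~\eqref{defr}, $\xi^{\mathrm{odd}}=-\sum_n\sr_n^Te_iD^{-n}\zeta^{-1}$. As $\sr(-z)\sr(z)^T=1$, this gives
\begin{equation}\label{J}
J=-e_i\zeta^{-1}+h,\qquad h\in\C^N[[\zeta^2]].
\end{equation}
The following computation is that of~\cite{G3,MT}, in our notation.

\begin{lemma}\label{lem:conj}
We have $\Gamma^{\pm\cf}\hat R=e^{-\varphi/2}\hat R\,\Gamma^{\pm\cg}$, where $\varphi\in\zeta^2\C[[\zeta]]$ and $D\varphi=(J,J)-(\xi,\xi)$.
\end{lemma}

\begin{proof}
Move the Gaussian operator in $\hat R$ past $e^{\langle T,\cg\rangle}$. This produces the factor $e^{\varphi/2}$, with
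\[
\varphi=\sum_{l,n\geq0}(-1)^{l+n}(J_{-l-1},V_{ln}J_{-n-1}).
\]
It also shifts $T$ by
\[
\sum_{l,n\geq0}(-1)^nz^lV_{ln}J_{-n-1}=\res_{z'=0}\frac{1-\sr(z)\sr(z')^{-1}}{z-z'}\cg(z')\,dz'=\cg_--\sr\cf_- .
\]
The total shift is $\cg-\sr\cf_-=\sr\cf_+$. Also $\langle\sr Q,\cg\rangle=\langle Q,\cf\rangle$, since $\sr$ is symplectic. Hence $\hat R\,\Gamma^\cg=e^{\varphi/2}\Gamma^\cf\hat R$, and the same holds for the opposite sign.

Finally, $V_{l-1,n}+V_{l,n-1}=\delta_{l0}\delta_{n0}-\sr_l\sr_n^T$ and $\sum_n(-1)^n\sr_n^TJ_{-n}=\xi$. Therefore
\[
D\varphi=\sum_{l,n\geq0}(-1)^{l+n}\big(J_{-l},(V_{l-1,n}+V_{l,n-1})J_{-n}\big)=(J,J)-(\xi,\xi).\qedhere
\]
\end{proof}

\subsection{Regularity at a critical point}

\begin{proposition}\label{prop:local}
The form $\kappa\,e^{\langle Q-\bar Q,\cf\rangle}\cA(Q+\Xi)\,\cA(\bar Q-\Xi)$ has regular trace at $P_i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:conj}, this form is obtained by applying $\hat R\otimes\hat R$ to the coefficients of
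\begin{equation}\label{loc1}
\kappa e^{-\varphi}\,e^{\langle T-\bar T,\cg\rangle}\cZ(T+\cg_+)\,\cZ(\bar T-\cg_+).
\end{equation}
So it suffices to treat~\eqref{loc1}. Factors that are even power series in $\zeta$ can be ignored. By~\eqref{var4} and~\eqref{J},
\[
\frac{d}{d\zeta}\log\frac{\kappa e^{-\varphi}}{d\zeta}=\frac1\zeta-\zeta\,(J,J)=2h_i-\zeta\,(h,h).
\]
Hence $\kappa e^{-\varphi}=\exp(2\int_0^\zeta h_i\,d\zeta)\,d\zeta$ up to such a factor. Put $H=\sum_{l\geq0}z^l(-D)^lh$. Repeated integration by parts gives
\[
\int_0^\zeta h_i\,d\zeta=D^{-1}(h_i\zeta^{-1})=\sum_{l\geq0}H^i_l\frac{\zeta^{2l+1}}{(2l+1)!!}.
\]
Furthermore, $\cg_+=H-[\zeta]e_i$, and the odd part of $\langle T,\cg\rangle$ is $\sum_lT^i_l\zeta^{2l+1}/(2l+1)!!$. Up to an even factor, \eqref{loc1} is therefore the result of substituting $T+H$ and $\bar T-H$ for $T$ and $\bar T$ in~\eqref{KdV}. Substituting even power series preserves regularity of the trace.
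\end{proof}

\section{The Hirota quadratic equations for the ancestor potential}\label{sec:anc}

\subsection{The one-forms $\omega_\nu$}
Let $k\in\Z^m$ with $\sum_ak_a=2$, let $\nu\in\Z^g$, and let $y\in\cT_+$. With a parameter $\lambda$, define
\begin{equation}\label{Y}
Y=y-2\se_1+\sum_a\big(k_a-s^y_a(\lambda)\big)\se_a+\sum_j\big(\nu_j-\sigma^y_j(\lambda)\big)\sfb_j .
\end{equation}
Thus $Y-y$ is a polynomial in $\lambda$ with coefficients in $\cT_0$. In every expression that depends on a point $p\in\Sigma$, we substitute $\lambda=x(p)$ after evaluating it. Put
\begin{equation}\label{omega}
\omega_\nu=\kappa\,\exp\big(\Phi_Y+\tfrac14\Omega(Y,Y)+\tfrac12\nu\cdot\rho^y(\lambda)\big),\qquad \Delta_a=\tfrac12Y+\chi_a(\mu).
\end{equation}
These expressions are expanded in Taylor series in $y$.

\begin{lemma}\label{lem:omega}
The form $\omega_\nu$ is holomorphic on $\Sigma^\circ$, has no monodromy along $A_j$ or around the poles, and satisfies $\omega_\nu(p+B_j)=\omega_{\nu+2e_j}(p)$. Near $\infty_a$,
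\begin{equation}\label{omegaexp}
\omega_\nu=(-1)^{k_1+\dots+k_{a-1}}\mu^{k_a-2}\exp\big(y_a(\mu)+\tfrac12\nu\cdot\rho^y(\lambda)+\Omega(\Delta_a,\Delta_a)\big)\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
At $\lambda=x$ we have $s_a^Y(x)=k_a-2\delta_{a1}$ and $\sigma^Y_j(x)=\nu_j$. So the monodromy of $\Phi_Y$ along $A_j$ and around the poles lies in $2\pi\I\Z$. By~\eqref{defOmega} and~\eqref{kappamon}, continuation along $B_j$ multiplies $\omega_\nu$ by
\[
\exp\big(2\Phi_{\sfb_j}+\Omega(\sfb_j,\sfb_j)+\Omega(Y,\sfb_j)+\rho^y_j(x)\big).
\]
Replacing $\nu$ by $\nu+2e_j$, and hence $Y$ by $Y+2\sfb_j$, has the same effect. Formula~\eqref{omegaexp} follows from~\eqref{defOmega}, \eqref{kappaexp}, and the parity of $\varepsilon_{ab}$.
\end{proof}

Fix $c\in\{0,1\}^g$. Below, $\sum_\nu$ denotes the sum over $\nu\in c+2\Z^g$. Each Taylor coefficient of $\omega_\nu$ is a polynomial in $\nu$ times $\exp(\frac{\pi\I}2\nu\cdot\Pi\nu+O(|\nu|))$. Since $\operatorname{Im}\Pi>0$, the sum converges locally uniformly, also with additional factors polynomial in $\nu$. In particular, the coefficients of $\sum_\nu\omega_\nu$ are meromorphic one-forms on $\Sigma$ without poles in $\Sigma^\circ$. Hence
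\begin{equation}\label{gauss}
\sum_a\res_{\infty_a}f\sum_\nu\omega_\nu=0,\qquad f\in\cO .
\end{equation}

\subsection{The ancestor equations}

\begin{theorem}\label{thm:anc}
For all $k$, $c$, and $n\geq0$,
\begin{equation}\label{AHQE}
\sum_a\res_{\infty_a}x^n\sum_\nu\omega_\nu\,\cA\big(Q+\tfrac12Q(Y)+\Xi\big)\,\cA\big(Q-\tfrac12Q(Y)-\Xi\big)=0 .
\end{equation}
\end{theorem}

\begin{proof}
Take the coefficient of a monomial in $\epsilon$, $Q$, and $y$. Each coefficient of $\cA$ in $\epsilon$ is a polynomial. So the sum over $\nu$ converges, and the orders of the poles of its terms are bounded. By Lemma~\ref{lem:omega} and~\eqref{Xi}, continuation along $B_j$ takes the term with index $\nu$ to the term with index $\nu+2e_j$. The other monodromies are trivial. The sum is therefore a meromorphic one-form on $\Sigma$, with poles only at the points $\infty_a$ and $P_i$.

Near $P_i$, substitute $Q\pm\frac12Q(Y)$ for $Q$ and $\bar Q$ in Proposition~\ref{prop:local}. These vectors are polynomial in $x$, hence even in $\zeta_i$. By~\eqref{Phif}, the result is the term with index $\nu$, up to a factor that is a holomorphic function of $x$. So every term has regular trace, and the residue at $P_i$ vanishes. The residue theorem now gives~\eqref{AHQE}.
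\end{proof}

\section{The Hirota quadratic equations for the descendent potential}\label{sec:desc}

\subsection{The Hirota equations}
We say that $\tau=\exp(F/\epsilon^2)$, with $F\in\C[[t,\epsilon]]$, is \emph{based at $u_0$} if the Hessian of $F$ in $t$ at $t=\epsilon=0$ equals $\Omega|_{u_0}$.

\begin{definition}
Such a $\tau$ satisfies the \emph{Hirota quadratic equations} if
\begin{multline}\label{HQE}
\sum_{a=1}^m(-1)^{k_1+\dots+k_{a-1}}\res_{\mu=\infty}\ \lambda^n\mu^{k_a-2}e^{y_a(\mu)}\\
\times\sum_{\nu\in c+2\Z^g}e^{\frac12\nu\cdot\rho^y(\lambda)}\,\tau(t+\epsilon\Delta_a)\,\tau(t-\epsilon\Delta_a)\,d\mu=0
\end{multline}
for all $n\geq0$, all $c\in\{0,1\}^g$, and all $k\in\Z^m$ with $\sum k_a=2$, identically in $y\in\cT_+$. In the $a$-th summand $\lambda=\mu^{n_a}$ and
\[
\Delta_a=\frac12\Big(y+\sum_b\big(k_b-s_b^y(\lambda)\big)\se_b+\sum_j\big(\nu_j-\sigma_j^y(\lambda)\big)\sfb_j\Big)-\se_a-[\mu^{-1}]_a .
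\]
\end{definition}

The equations depend only on $g$ and $n_1,\dots,n_m$. To read them, divide by $\tau(t)^2$ and use
\begin{equation}\label{box}
\frac{\tau(t+\epsilon v)\tau(t-\epsilon v)}{\tau(t)^2}=\exp(\square_vF),\qquad \square_vF=\sum_{j\geq1}\frac{2\epsilon^{2j-2}}{(2j)!}\partial_v^{2j}F .
\end{equation}
The coefficient of each monomial in $t,y,\epsilon$ is a formal Laurent series in $\mu^{-1}$. Since $\square_vF=\Omega(v,v)$ at $t=\epsilon=0$, the sum over $\nu$ converges coefficientwise, as in Section~\ref{sec:anc}.

\begin{theorem}\label{thm:desc}
Let $\cD$ be the total descendent potential of a Hurwitz Dubrovin--Frobenius manifold, for any primary differential and any calibration. Let $K$ be the constant form in~\eqref{K}. Then $\tau=e^{K(t,t)/2\epsilon^2}\cD$ satisfies~\eqref{HQE}.
\end{theorem}

\begin{proof}
By~\eqref{Giv} and~\eqref{K}, $\tau$ is based at $u_0$. The substitution $t\mapsto\epsilon t$ is injective on $\C[[t,\epsilon]]$. It turns~\eqref{box}, for $v=\Delta_a$, into
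\[
e^{\Omega(\Delta_a,\Delta_a)}\,\cA\big(Q(t)+Q(\Delta_a)\big)\,\cA\big(Q(t)-Q(\Delta_a)\big)\,\cA(Q(t))^{-2}.
\]
By~\eqref{Xi}, $Q(\Delta_a)$ is the expansion of $\frac12Q(Y)+\Xi$ at $\infty_a$. In view of~\eqref{omegaexp}, Equation~\eqref{HQE} becomes~\eqref{AHQE} divided by $\cA(Q(t))^2$.
\end{proof}

\begin{remark}
Let $g=0$ and $(n_1,n_2)=(1,1)$. Write the vector $(k_1,k_2)$ as $(1+k,1-k)$, let $\mathfrak h(l)$ be the harmonic numbers, and put
\[
s_1(x)=\sum_{l\geq0}q^2_l\frac{x^l}{l!},\qquad t_{1,l}=-t_{2,l}=\frac{q^1_{l-1}-2\mathfrak h(l)q^2_l}{2\,l!}.
\]
Then~\eqref{HQE} becomes the explicit Hirota equation of~\cite[Section 7.3]{CLPS1}, with the calibration parameter of that paper equal to $\pi\I$. To see this, shift $q^2_0$ in both factors by the same polynomial in $\lambda$. This is allowed because the equations hold for all $n$.
\end{remark}

\section{The Hirota equations and the Dubrovin--Zhang hierarchy}\label{sec:equiv}

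\subsection{From tau-functions to the Hirota equations}

\begin{proposition}\label{prop:all}
If $\tau$ is a tau-function of the Dubrovin--Zhang hierarchy, then $e^{K(t,t)/2\epsilon^2}\tau$ satisfies~\eqref{HQE}.
\end{proposition}

\begin{proof}
The derivations $\epsilon\partial_v$ act on $\cR$. So~\eqref{DZ} expresses $\square_vF$ as an element of $\cR$ that does not depend on the tau-function. Hence, after division by the square of $e^{K(t,t)/2\epsilon^2}\tau$, each coefficient in $y$ of~\eqref{HQE} is the value of a fixed element of $\cR$. By Theorem~\ref{thm:desc} this element vanishes on the solution $w^{top}$ given by $\cD$.

It remains to see that evaluation on $w^{top}$ is injective on $\cR$. At $\epsilon=0$, the string equation shows that along the $X$-axis $w^{top}$ moves with velocity $e$. At $t=\epsilon=0$ we therefore have
\[
\partial_v\partial_X^lw^{top}_\alpha=e^{l+1}W(\st_{\alpha,0},v)=\big(\Psi e_\alpha,\psi(\sD^lv)\big).
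\]
By Proposition~\ref{prop:times}, these linear forms in $v$ are linearly independent. So the series $\partial^l_Xw^{top}_\alpha|_{\epsilon=0}$ satisfy no relation. Apply this to the lowest order term in $\epsilon$ of an element of the kernel.
\end{proof}

\subsection{The linearized equations}
In this subsection the point $u_0$ is fixed. We need two classical facts.

The first is Serre duality. Suppose that formal Laurent one-forms $\vartheta_a$ at the points $\infty_a$ satisfy
\[
\sum_a\res_{\infty_a}f\vartheta_a=\sum_im_if(P_i)\qquad\text{for all }f\in\cO .
\]
Then they are the expansions of a meromorphic one-form on $\Sigma$ whose only poles in $\Sigma^\circ$ are simple poles at the $P_i$, with residues $-m_i$.

The second concerns the theta functions of order two,
\[
\Theta_c(\mathsf v)=\sum_{\nu\in c+2\Z^g}\exp\big(\tfrac{\pi\I}2\nu\cdot\Pi\nu+2\pi\I\,\nu\cdot\mathsf v\big).
\]
They have no common zero and define a finite map from the Jacobian to a projective space~\cite[Section 6]{Mum}.

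\begin{lemma}\label{lem:linear}
Let $y=0$ and $k=2e_1$, and let $L$ be a linear form on $\cT_0$. Suppose that for every $c$ the series $\sum_\nu\omega_\nu L(\Delta_a)$ are the expansions of a meromorphic one-form $\vartheta_c$ whose only poles in $\Sigma^\circ$ are simple poles at the $P_i$. Then $L=\sum_iC_i\psi_i$, where
\[
\res_{P_i}\vartheta_c=-C_i\,\frac{\kappa}{d\zeta_i}(P_i)\,\Theta_c(\Ab(P_i))
\]
for every $c$ with $\Theta_c(\Ab(P_i))\neq0$.
\end{lemma}

\begin{proof}
Here $\sum_\nu\omega_\nu=\kappa\,\Theta_c(\Ab)$ and $\Delta_a=\chi_a(\mu)+\frac12\sum\nu_j\sfb_j$. Whenever $\Theta_c(\Ab)$ is not identically zero, consider the meromorphic function
\[
\gamma=\frac{\vartheta_c-\frac12\sum_\nu\sum_j\nu_jL(\sfb_j)\,\omega_\nu}{\kappa\,\Theta_c(\Ab)}
\]
on the universal cover of $\Sigma$. Its expansion at $\infty_a$ is $L(\chi_a(\mu))$. So $\gamma$ does not depend on $c$, is holomorphic at the poles of $x$, and vanishes at $\infty_1$.

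Along $B_j$ the numerator increases by $L(\sfb_j)\sum_\nu\omega_\nu$, by Lemma~\ref{lem:omega}. So $\gamma$ has $B$-periods $L(\sfb_j)$, and its $A$-periods vanish. Since the $\Theta_c$ have no common zero, the only singularities of $\gamma$ are simple poles at the $P_i$. Denote their principal parts by $-C_i/\zeta_i$. By (U), $\gamma=\sum C_i\xi_i$. Now compare the expansions and the $B$-periods, using~\eqref{xi}.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $G$ be a symmetric bilinear form on $\bT$ such that
\begin{equation}\label{lin}
\sum_a\res_{\infty_a}x^n\sum_\nu\omega_\nu\,G(\Delta_a,\Delta_a)=0
\end{equation}
for all $n,k,c$, identically in $y$. Then there are constants $C_i$ such that $G=\sum_iC_i\,\psi_i\otimes\psi_i$ on $\cT_0\times\cT$.
\end{proposition}

\begin{proof}
\emph{Step 1: a derivation of $\cO$.} For $f,h\in\cO$ put
\begin{align*}
\Lambda(h)&=\sum_a\res_{\infty_a}h\sum_\nu\omega_\nu\,G(\Delta_a,\Delta_a),\\
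\Lambda_f(h)&=\sum_a\res_{\infty_a}h\sum_\nu\omega_\nu\,G(\Delta_a,[f]).
\end{align*}
Replace $y$ by $y+[f]$ in~\eqref{lin} and expand in $f$. Then $\Delta_a$ becomes $\Delta_a+\frac12[f]$. Since $\Omega([f],\sfb_j)=0$, the form $\omega_\nu$ is multiplied by $e^f$ and by a further factor independent of $\nu$. That factor is an invertible series in $y,f$ with coefficients in $\C[x]$. It can be dropped, because~\eqref{lin} holds for all $n$. The term $G([f],[f])$ contributes nothing by~\eqref{gauss}. Thus
\[
\Lambda(e^f)+\Lambda_f(e^f)=0 .
\]
The multilinear parts of orders one, two, and three are
\begin{gather}
\Lambda(f)=-\Lambda_f(1),\label{order1}\\
\Lambda(f_1f_2)=-\Lambda_{f_1}(f_2)-\Lambda_{f_2}(f_1),\notag\\
\Lambda(f_1f_2h)=-\Lambda_{f_1}(f_2h)-\Lambda_{f_2}(f_1h)-\Lambda_h(f_1f_2).\notag
\end{gather}
Apply the second identity to the pair $f_1f_2$, $h$ and compare with the third. This gives
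\[
\Lambda_{f_1f_2}(h)=\Lambda_{f_1}(f_2h)+\Lambda_{f_2}(f_1h).
\]
Also $\Lambda_x=0$, since $[x]$ is trivial. So $h\,df\mapsto\Lambda_f(h)$ is a linear form on the module of K\"ahler differentials $\Omega^1_\cO/\cO\,dx$. This module is the direct sum of the cotangent lines at the $P_i$. Hence
\begin{equation}\label{der}
\Lambda_f(h)=\sum_im_i\,\psi_i([f])\,h(P_i),
\end{equation}
with $m_i$ independent of $f$ and $h$.

Take $y=0$ and $k=2e_1$. By~\eqref{der} and Serre duality, Lemma~\ref{lem:linear} applies to $L=G(\cdot,[f])$. It gives $G(v,[f])=\sum C_i\psi_i(v)\psi_i([f])$ for $v\in\cT_0$, with $C_i$ independent of $f$.

Each form $\psi_i\otimes\psi_i$ solves~\eqref{lin}. This follows by differentiating~\eqref{gauss}, with $f=x^n$, in $u^i$, using~\eqref{omegaexp} and~\eqref{var2}. After subtracting $\sum C_i\psi_i\otimes\psi_i$, we may therefore assume that $G(\cT_0,[\cO])=0$. We have to show that $G(\cT_0,\cT)=0$.

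Now $G(\Delta_a,[f])=\frac12G(y,[f])$ for all $y,k,\nu$. So $\Lambda_f=0$ by~\eqref{gauss}, and $\Lambda=0$ by~\eqref{order1}. Serre duality gives the following.
\begin{itemize}
\item[($*$)] Coefficientwise in $y$, the series $\sum_\nu\omega_\nu G(\Delta_a,\Delta_a)$ are the expansions of a meromorphic one-form $\vartheta$ on $\Sigma$ without poles in $\Sigma^\circ$.
\end{itemize}

\emph{Step 2: $G$ vanishes on $\cT_0\times\cT_0$.} Consider the map
\[
\per\colon\cT_0\to\C^{m-1}\oplus\C^g\oplus\C^g,\qquad \per(v)=\Big(s^v,\ \sigma^v,\ \big(\tfrac1{2\pi\I}\Omega(v,\sfb_j)\big)_j\Big),
\]
where $\C^{m-1}$ is the hyperplane $\sum s_a=0$. Its kernel is $[\cO]$. The image of $\cT_0\cap\cT_+$ is the whole third summand, because the functions $\Ab_j$ are linearly independent. So $\per$ is surjective, and $G|_{\cT_0\times\cT_0}$ descends to its target.

Let $y\in\cT_0\cap\cT_+$, and put $\gamma_\nu(p)=\frac12\per(Y)+(0,0,\Ab(p))$. Then
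\begin{gather*}
\per(\Delta_a)=\gamma_\nu+(e_1-e_a,0,0)\quad\text{near }\infty_a,\\
\gamma_\nu(p+A_j)=\gamma_\nu(p)+(0,0,e_j),\qquad \gamma_\nu(p+B_j)=\gamma_{\nu+2e_j}(p)+(0,-e_j,0).
\end{gather*}
Thus $\vartheta=\sum_\nu\omega_\nu G(\gamma_\nu,\gamma_\nu)$ near $\infty_1$, and hence everywhere. Compare this with the expansion of $\vartheta$ at $\infty_a$, and use that $\vartheta$ is single-valued. We obtain
\begin{equation}\label{gamma}
\sum_\nu\omega_\nu\big(2G(\gamma_\nu,\gamma)+G(\gamma,\gamma)\big)=0
\end{equation}
for each of the vectors $\gamma=(e_1-e_a,0,0)$, $(0,0,e_j)$, $(0,-e_j,0)$.

Fix $p\in\Sigma'$. The left-hand side of~\eqref{gamma} is entire in $y$, so we may give $y$ numerical values. Let $\mathsf v$ be the third component of $\gamma_0(p)$. It runs over $\C^g$ as $y$ varies. We have $\omega_\nu=\omega_0\exp(\frac{\pi\I}2\nu\cdot\Pi\nu+2\pi\I\,\nu\cdot\mathsf v)$. So~\eqref{gamma} says that, for all $c$,
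\[
\big(2G(\gamma_0,\gamma)+G(\gamma,\gamma)\big)\Theta_c(\mathsf v)+\frac1{2\pi\I}\sum_jG(\per\sfb_j,\gamma)\frac{\partial\Theta_c}{\partial\mathsf v_j}(\mathsf v)=0 .
\]
The map to projective space defined by the $\Theta_c$ is then constant along the vector with components $G(\per\sfb_j,\gamma)$. Since this map is finite, the vector is zero.

As the $\Theta_c$ have no common zero, it follows that $2G(\gamma_0,\gamma)+G(\gamma,\gamma)=0$ for all $y$ and $k$. Varying $y$ and $k$, we see that $G(\per(\cdot),\gamma)$ also vanishes on all $\se_{a,l}$ and $\se_1-\se_a$. The vectors $\gamma$ span the target of $\per$, so $G(\cT_0,\cT_0)=0$.

\emph{Step 3: the remaining directions.} Let $y\in\cT_+$ be arbitrary and $k=2e_1$. By Step 2, $G(\Delta_a,\Delta_a)=G(y,\Delta_a|_{y=0})+O(y^2)$. The linear term in $y$ of ($*$) shows that Lemma~\ref{lem:linear} applies to $L=G(y,\cdot)$, with all residues at the $P_i$ equal to zero. Hence $G(y,\cT_0)=0$. Since $\cT=\cT_0+\cT_+$, the proof is complete.
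\end{proof}

\subsection{The equivalence}
Call $h\in\C[[t,\epsilon]]$ \emph{inessential} if $\partial_vh=0$ for all $v\in\cT_0$. This means that $h$ depends only on $\epsilon$ and on the coefficients of positive powers of $x$ in $s,\sigma,\rho$. Then $\square_{\Delta_a}h=\square_{y/2}h$ does not depend on $a$, $\mu$, or $\nu$. So the factor $e^{h/\epsilon^2}$ drops out of~\eqref{HQE}. This turns out to be the only difference between the two descriptions of the hierarchy.

\begin{theorem}\label{thm:equiv}
Let $\tau$ be based at $u_0$. Then $\tau$ satisfies the Hirota quadratic equations~\eqref{HQE} if and only if
\[
\tau=\exp\Big(\frac{\frac12K(t,t)+h}{\epsilon^2}\Big)\,\tau_{DZ},
\]
where $\tau_{DZ}$ is a tau-function of the Dubrovin--Zhang hierarchy and $h$ is inessential.
\end{theorem}

\begin{proof}
One implication follows from Proposition~\ref{prop:all}. For the other, we discard all terms affine in $t$, since they affect neither~\eqref{DZ} nor~\eqref{HQE}. We grade $\C[[t,\epsilon]]$ by $\deg t=1$ and $\deg\epsilon=2$. The linear forms $\psi_i$ are taken at $u_0$. They are linearly independent on $\cT_0$ by~\eqref{xi}, because the $\xi_i$ are. We begin with two observations.

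(a) Let $\mathcal V$ be $\cT_0$ or $\cT$. Suppose that $H$ has no affine terms and that
\[
\partial_v\partial_{v'}H=\sum_iC_i(t,\epsilon)\psi_i(v)\psi_i(v'),\qquad v\in\mathcal V,\ v'\in\cT .
\]
Then $H=\sum_if_i(\psi_i(t),\epsilon)+h$ with $\partial_vh=0$ for all $v\in\mathcal V$.

Indeed, choose $v_i\in\cT_0$ with $\psi_j(v_i)=\delta_{ij}$. Then $\partial_{v_i}H$ depends on $t$ only through $\psi_i(t)$, and we let $f_i$ be its primitive without constant term. If $v\in\mathcal V$ and $\psi(v)=0$, then $\partial_vH$ is independent of $t$, hence zero. This proves (a). For $\mathcal V=\cT$ we get $h=0$.

(b) Let $F_1$ solve~\eqref{DZ}, and let $\sum_if_i(\psi_i(t),\epsilon)$ be nonzero, homogeneous of degree $n\geq3$, and without affine terms. Then some solution $F_2$ of~\eqref{DZ} satisfies $F_2-F_1=\sum_if_i$ up to terms of higher degree.

To see this, let $F_2$ be the solution whose initial condition is that of $F_1$ plus
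\begin{equation}\label{init}
\sum_i\Psi_{i1}\Psi_{i\alpha}f_i''(\Psi_{i1}X,\epsilon).
\end{equation}
Let $H$ be the lowest homogeneous part of $F_2-F_1$, of degree $n'\geq3$. The coefficient of $\epsilon^j$ in $W^\epsilon$ contains at most $j$ derivatives. So the terms with $j>0$ contribute to the difference of the two equations~\eqref{DZ} only in degrees above $n'-2$. Since $\partial_iW=\psi_i\otimes\psi_i$, observation (a) applies with $\mathcal V=\cT$ and gives $H=\sum\tilde f_i(\psi_i(t),\epsilon)$. The expression~\eqref{init} determines the $f_i$, because $\Psi$ is invertible and $\Psi_{i1}\neq0$. Comparing the initial conditions, we find $n'=n$ and $\tilde f_i=f_i$. This proves (b).

Now let $\tau=\exp(F/\epsilon^2)$ satisfy~\eqref{HQE}. Suppose that
\[
F'=F_1+\tfrac12K(t,t)+h
\]
agrees with $F$ in degrees below $n$, where $F_1$ solves~\eqref{DZ} and $h$ is inessential. For $n=3$ we can take any $F_1$ and $h=0$. Let $H$ be the part of degree $n$ of $F-F'$.

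Both $F$ and $F'$ give solutions of~\eqref{HQE}. The $j$-th term of $\square_vH$ has degree $n+2j-4$. Hence
\[
e^{\square_vF}-e^{\square_vF'}=e^{\Omega(v,v)}\partial_v^2H+\text{terms of degree above }n-2 .
\]
By~\eqref{omegaexp}, the coefficient of each monomial in $t,\epsilon$ in the Hessian of $H$ solves~\eqref{lin}. Proposition~\ref{prop:rigid} and (a) give $H=\sum f_i(\psi_i(t),\epsilon)+h'$, with $h'$ inessential. By (b), we can change $F_1$ and $h$ in degrees at least $n$ so that $F'$ agrees with $F$ in degree $n$ as well. These corrections converge in $\C[[t,\epsilon]]$, and the limit of $F_1$ solves~\eqref{DZ}.
\end{proof}

\begin{remark}
If the primary differential is single-valued, which is always the case for $g=0$, then $\one\in\cT_0$ and $h$ does not affect $w$. Theorem~\ref{thm:equiv} is then a bijection between the formal solutions of the Dubrovin--Zhang hierarchy through $u_0$ and the solutions of~\eqref{HQE} based at $u_0$, taken modulo affine and inessential terms in $F$.
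\end{remark}

\section{The Lax formulation}\label{sec:lax}

\subsection{The wave operator}
Let $\tau=\exp(F/\epsilon^2)$ solve~\eqref{HQE}, where $F$ has no affine terms. Then $\tau(\epsilon t)$ equals $e^{\Omega(t,t)/2}$ times a series $1+O(\epsilon)$ whose coefficients are polynomial functions of $t$. So $t$ may be given numerical values. Following~\cite{EM,BE}, we introduce $\rho_0\in\C^g$ and put
\[
Z(t,\rho_0)=\sum_{\nu\in\Z^g}e^{-\nu\cdot\rho_0}\,\tau\Big(\epsilon\big(t+\textstyle\sum_j\nu_j\sfb_j\big)\Big).
\]
The coefficients of $Z$ in $\epsilon$ are entire on finite-dimensional subspaces. The leading one is a Gaussian times a Riemann theta function, and we work where it does not vanish. For $g=0$ we simply have $Z(t)=\tau(\epsilon t)$.

We regard $\rho_0$ as the constant term of $\rho$ and include it in $t$. There are now $2g+m-1$ independent polynomials among $s,\sigma,\rho$, and we write any one of them as $\sum_{l\geq0}q_lx^l$. Let $\iota_{ba}=-1$ for $b<a$ and $\iota_{ba}=1$ otherwise. Define $m\times m$ matrices by
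\begin{align*}
\cP_{ba}(\mu)&=\iota_{ba}\,\mu^{\delta_{ab}-1}\,Z(t+\se_b-\se_a-[\mu^{-1}]_a)/Z(t),\\
\cP^*_{ab}(\mu)&=\iota_{ba}\,\mu^{\delta_{ab}-1}\,Z(t-\se_b+\se_a+[\mu^{-1}]_a)/Z(t).
\end{align*}
Put $\partial=\sum_a\partial/\partial t_{a,1}$. Let $P$ and $P^*$ be the pseudo-differential operators with left symbol $\cP$ and right symbol $\cP^*$, respectively. Both are of the form $1+O(\partial^{-1})$.

\subsection{The Sato equations}

\begin{theorem}\label{thm:lax}
The operator $\cL=P\diag(\partial^{n_1},\dots,\partial^{n_m})P^{-1}$ is a differential operator, and for $l\geq1$
\begin{equation}\label{Sato}
\frac{\partial P}{\partial t_{a,l}}=-\big(PE_a\partial^lP^{-1}\big)_-P,\qquad
\frac{\partial P}{\partial q_l}=\Big(\frac{\partial P}{\partial q_0}P^{-1}\cL^l\Big)_-P .
\end{equation}
Consequently,
\[
\frac{\partial\cL}{\partial t_{a,l}}=\big[(PE_a\partial^lP^{-1})_+,\cL\big],\qquad
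\frac{\partial\cL}{\partial q_l}=\Big[\Big(\frac{\partial P}{\partial q_0}P^{-1}\cL^l\Big)_-,\cL\Big].
\]
\end{theorem}

\begin{proof}
Write the product $Z(t+\Delta,\rho_0-\frac12\rho^y(\lambda))\,Z(t-\Delta,\rho_0+\frac12\rho^y(\lambda))$, with $\Delta=\Delta_a|_{\nu=0}$, as a sum over $\nu',\nu''\in\Z^g$. If $\nu'+\nu''$ is fixed, then $\nu=\nu'-\nu''$ runs over a coset of $2\Z^g$. The sum over $\nu$ is $e^{-(\nu'+\nu'')\cdot\rho_0}$ times the sum in~\eqref{HQE}, taken at the point $\epsilon(t+\frac12\sum(\nu'_j+\nu''_j)\sfb_j)$. So~\eqref{HQE} remains true when the sum over $\nu$ is replaced by this product.

Take $k=e_b+e_{b'}$. Let $\hat y(\lambda)$ denote the shift of the variables $(s(0),\sigma(0),\rho_0)$ by $(s^y(\lambda),\sigma^y(\lambda),\rho^y(\lambda))$. Since the identity holds for all $t$ and $n$, we may shift $t$ by $\frac12(y-\hat y(\lambda)+\se_b-\se_{b'})$. For the same reason we may then divide by $Z(t+y-\hat y(\lambda))Z(t)$. The result is
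\begin{equation}\label{bil}
\sum_a\res_{\mu=\infty}\mu^{n_an}\,\cP_{ba}\big(t+y-\hat y(\mu^{n_a}),\mu\big)\,e^{y_a(\mu)}\,\cP^*_{ab'}(t,\mu)\,d\mu=0 .
\end{equation}

If $A$ has left symbol $A(\mu)$ and $B$ has right symbol $B(\mu)$, then the coefficient of $\mu^{-1}$ in $A(\mu)B(\mu)$ equals the coefficient of $\partial^{-1}$ in $AB$. Differentiating~\eqref{bil} $j$ times in $y$ along $\sum_a\se_{a,1}$ multiplies the first operator by $\partial^j$ on the left. If the coefficient of $\partial^{-1}$ in $\partial^jAB$ vanishes for all $j\geq0$, then $(AB)_-=0$.

For $n=0$ we obtain $(PP^*)_-=0$, so $P^*=P^{-1}$. For $n=1$ we obtain $\cL_-=0$. For $n=0$, one further derivative in $y$ along $t_{a,l}$ or $q_l$ gives
\[
\Big(\frac{\partial P}{\partial t_{a,l}}P^{-1}+PE_a\partial^lP^{-1}\Big)_-=0,\qquad
\Big(\frac{\partial P}{\partial q_l}P^{-1}-\frac{\partial P}{\partial q_0}P^{-1}\cL^l\Big)_-=0 .
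\]
These are the equations~\eqref{Sato}.
\end{proof}

The first family in~\eqref{Sato} is the $(n_1,\dots,n_m)$-reduction of the $m$-component KP hierarchy~\cite{KvdL}. Flows of the second kind are known from the hierarchies associated with toroidal Lie algebras~\cite{Bil,IT,KIT}. Here there is one series of them for each element of a basis of $H^1(\Sigma^\circ,\C)$.

\subsection{The constrained KP hierarchy}
Let $g=0$, $n_1=n$, $n_2=\dots=n_m=1$, and $\one=\se_{1,1}$. Then $p=\Phi_\one$ is a global coordinate on $\Sigma$, and
\begin{equation}\label{rational}
x=p^n+a_2p^{n-2}+\dots+a_n+\sum_{b=2}^m\frac{r_b}{p-p_b}.
\end{equation}
The $N$ numbers $a_j,r_b,p_b$ are coordinates on $M$. We return to the unscaled times. Let $P_1$ be the scalar operator in $\epsilon\partial_X$ with left symbol $\cP_{11}$.

\begin{corollary}\label{cor:cKP}
For every solution of the Dubrovin--Zhang hierarchy, the operator $L=P_1(\epsilon\partial_X)^nP_1^{-1}$ has the form
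\[
L=(\epsilon\partial_X)^n+\hat a_2(\epsilon\partial_X)^{n-2}+\dots+\hat a_n+\sum_{b=2}^m\hat r_b\,(\epsilon\partial_X-\hat p_b)^{-1}
\]
and satisfies $\epsilon\,\partial L/\partial t_{1,l}=[(L^{l/n})_+,L]$. Its coefficients are elements of $\cR$ that equal $a_j,r_b,p_b$ at $\epsilon=0$. They therefore define an invertible Miura transformation. It takes the Dubrovin--Zhang hierarchy to the vector constrained KP hierarchy, extended by the remaining flows in~\eqref{Sato}.
\end{corollary}

\begin{proof}
Let $\tau=\exp(F/\epsilon^2)$ be the solution of~\eqref{HQE} given by Proposition~\ref{prop:all}. Take the $(1,1)$ entry of~\eqref{bil}, with $y$ in the span of the $\se_{1,l}$. The summands with $a\geq2$ vanish if the power of $\lambda$ is zero. As in the previous proof, this gives the KP equations for $P_1$.

Put $v_b=\se_1-\se_b$ and $\phi_b^\pm=\tau(t\pm\epsilon v_b)/\tau(t)$. The first power of $\lambda$ gives $L_-=-\sum_b\phi_b^+(\epsilon\partial_X)^{-1}\phi_b^-$. This is the stated form, with
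\[
\hat r_b=-\exp(\square_{v_b}F),\qquad \hat p_b=\epsilon^{-1}\partial_X\big(F(t)-F(t-\epsilon v_b)\big).
\]
Both lie in $\cR$ by~\eqref{DZ}. At $\epsilon=0$ we have $\hat p_b=\Omega(\one,v_b)=p(\infty_b)=p_b$. Since $\kappa=dp$, Equation~\eqref{kappaexp} gives $r_b=-e^{\Omega(v_b,v_b)}$, which is the value of $\hat r_b$ at $\epsilon=0$.

Finally, consider
\[
\hat p(\mu)=\mu+\epsilon\partial_X\log\cP_{11}=\mu+\epsilon^{-1}\partial_X\big(F(t-\epsilon[\mu^{-1}]_1)-F(t)\big).
\]
Its coefficients lie in $\cR$, and at $\epsilon=0$ it is the expansion of $p$ at $\infty_1$. The operator $L_+$ is determined recursively by the following condition: after replacing $\epsilon\partial_X$ by $\epsilon\partial_X+\hat p(\mu)$, it maps $1$ to $\mu^n+O(\mu^{-1})$. So $\hat a_j\in\cR$, and at $\epsilon=0$ the symbol of $L_+$ is the polynomial part of~\eqref{rational}.
\end{proof}

\end{document}
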